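\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\dH{{\mathbb H}}
\newcommand\dT{{\mathbb T}}
\newcommand\dL{{\mathbb L}}
\newcommand\Nn{{\mathcal N}}
\newcommand\Ff{{\mathcal F}}
\newcommand\Ss{{\mathcal S}}
\newcommand\Zz{{\mathcal Z}}
\newcommand\eps{\varepsilon}
\newcommand\half{\tfrac12}
\newcommand\Tr{{\rm Tr}\,}
\newcommand\re{{\rm Re}\,}
\newcommand\dG{d\Gamma}
\newcommand\dq{\,d\bar p}
\newcommand\fLY{f_{\rm LY}}
\newcommand\wick[1]{{:}#1{:}}
\renewcommand\rho\varrho

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{Lemma}

\begin{document}

\title{\bf Free Energy of a Dilute Bose Gas:\\ The Lee--Yang Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the free energy per unit volume of a three-dimensional Bose gas in the thermodynamic limit, one order beyond the first correction to the ideal gas. Let $a$ be the scattering length, and let $\rho_0$ be the condensate density of the ideal gas at density $\rho$ and temperature $T$. For small $a^3\rho$, the interaction changes the free energy by
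$4\pi a(2\rho^2-\rho_0^2)-\frac{16\sqrt\pi}{3}T(a\rho_0)^{3/2}$,
up to an error of order $(a\rho)^2(T+a\rho)^{1/2}$ times a power of $|\ln a^3\rho|$. We prove both the lower and the upper bound, for all repulsive radial potentials of finite range, including hard spheres, and uniformly for $T$ at most of the order of the critical temperature. The lower bound comes from a comparison with a reflection positive classical spin system. The upper bound uses a quantum channel that removes close pairs of particles.
\end{abstract}

\numberwithin{equation}{section}

\section{Introduction and Main Result}

The thermodynamics of a Bose gas at low density $\rho$ is expected to depend on the interaction, to the first few orders, only through the scattering length $a$. At zero temperature this is well understood. In units where $\hbar=2m=k_{\rm B}=1$, the ground state energy per unit volume is
\begin{equation}\label{lhy}
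4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{a^3\rho}+\dots\Big)\,.
\end{equation}
The first term was established in \cite{dyson,LY98}. The second was obtained as a lower bound in \cite{FS} and as an upper bound in \cite{YY,BBCOS}. The expansion has been extended to temperatures $T$ of order $a\rho$, and slightly above, in \cite{HHNST,HHST,FGJMOT}.

The critical temperature for Bose--Einstein condensation is of the much larger order $\rho^{2/3}$. For such temperatures, Seiringer \cite{Sei} proved that the free energy exceeds that of the ideal gas by at least
\begin{equation}\label{first}
4\pi a(2\rho^2-\rho_0^2)\big(1-C(a\rho^{1/3})^{\alpha}\big)\,,\qquad \alpha\approx 0.00087\,,
\end{equation}
where $\rho_0$ is the condensate density of the ideal gas. Matching upper bounds were given by Yin \cite{Yin} for bounded potentials, and by Basti, Boccato, Cenatiempo and Deuchert \cite{BBCD} for potentials in $L^3$.

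The next term should be $-\frac{16\sqrt\pi}3T(a\rho_0)^{3/2}$. It arises from the thermal occupation of Bogoliubov's quasi-particles, a picture that goes back to Lee and Yang \cite{LY58}; see also \cite{NRS}. Related expansions are known in the mean-field limit \cite{DNN} and, as an upper bound, in the Gross--Pitaevskii limit \cite{BDS}. Very recently, Brooks, Oldenburg and Saint Aubin \cite{BOS} obtained this term as an upper bound in the thermodynamic limit, for integrable potentials and with an error $O(\rho^{7/3-h})$ for any $h>0$. To our knowledge, (\ref{first}) has remained the best lower bound for $T\sim\rho^{2/3}$, and for hard spheres not even the first correction was known as an upper bound at these temperatures.

We prove the expansion including the Lee--Yang term, from both sides and for all potentials admitted in the main theorem of \cite{Sei}.

The lower bound has three steps. We first replace the potential by a weak interaction on a lattice. As in the Dyson lemma of \cite{dyson,LSS,Sei}, we pay with kinetic energy at high momenta, and we complete a square, as in \cite{FS,Brooks}. We do this with {\it bounded} test operators, so that no a priori information on the state is needed. We then pass to a classical field by the Berezin--Lieb inequality \cite{ber,lie} for the relative entropy \cite{LNR}; see also \cite{Liang}. After adding suitable noise, this field obeys the infrared bound of \cite{FSS}. Finally, we compare it with a Gaussian field using Talagrand's inequality \cite{Tal}, with estimates in the spirit of \cite{BG}.

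In the upper bound, correlations are described by the scattering solution at short distances and by a Bogoliubov transformation at larger ones, as in \cite{BCGOPS,BBCOS}. In place of a Jastrow factor we use a quantum version of Mat\'ern's thinning of point processes \cite{Mat}. This operation preserves the trace, so there is no normalization factor to estimate.

\subsection{Definition of the Model}

Let $\Lambda$ be the three-dimensional torus of side $L$, with volume $|\Lambda|$. On symmetric functions in $L^2(\Lambda^N)$ we consider
\begin{equation}
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<k}v(x_i-x_k)\,.
\end{equation}
The potential $v:\R^3\to[0,\infty]$ is measurable and radial, and it vanishes for $|x|>R_0$. Differences of points are taken on the torus, and $H_N$ is defined through its quadratic form. With $\beta=1/T$, the free energy per unit volume is
\begin{equation}
f(\beta,\rho)=-\lim\frac1{\beta|\Lambda|}\ln\Tr e^{-\beta H_N}\,,
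\end{equation}
where $L\to\infty$ and $N/|\Lambda|\to\rho$.

Let $\Ff$ be the bosonic Fock space, $\Nn$ the number operator, $\dH=\bigoplus_NH_N$, and $S$ the von Neumann entropy. We use the following standard facts \cite{rob,rue}. The limit $f$ exists and is convex in $\rho$. Moreover, the ensembles are equivalent: if $\Gamma_L$ are states on $\Ff$ with $\Tr\Nn\Gamma_L/|\Lambda|\to\rho$ and $\Tr\Nn^2\Gamma_L=O(|\Lambda|^2)$, then
\begin{equation}\label{ens}
f(\beta,\rho)\le\liminf|\Lambda|^{-1}\big(\Tr\dH\Gamma_L-TS(\Gamma_L)\big)\,.
\end{equation}

\subsection{Ideal Bose Gas}

Write $d\bar p=(2\pi)^{-3}dp$. For $v=0$ the free energy is
\begin{equation}
f_0(\beta,\rho)=\mu_0\rho+T\int_{\R^3}\ln\big(1-e^{-\beta(p^2-\mu_0)}\big)\dq\,.
\end{equation}
Here $\mu_0\le0$ is determined by $\int(e^{\beta(p^2-\mu_0)}-1)^{-1}\dq=\rho-\rho_0$, where
\begin{equation}
\rho_0=[\rho-\rho_c(\beta)]_+\,,\qquad\rho_c(\beta)=\zeta(3/2)(4\pi\beta)^{-3/2}\,.
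\end{equation}
In particular $\mu_0\rho_0=0$, and $\beta\mu_0$ depends only on $\beta\rho^{2/3}$.

\subsection{Scattering Length}

The scattering length is defined by
\begin{equation}\label{scat}
4\pi a=\inf\Big\{\int_{\R^3}|\nabla\phi|^2+\half v\phi^2\ :\ \phi(x)\to1\text{ as }|x|\to\infty\Big\}\,;
\end{equation}
see \cite[Appendix C]{oberw}. We assume $a>0$. The minimizer $\phi_v$ is radial and solves $-\Delta\phi_v+\half v\phi_v=0$ weakly. The function $\omega=1-\phi_v$ is the Newton potential of a non-negative radial measure of mass $4\pi a$. It equals $a/|x|$ for $|x|\ge R_0$, and
\begin{equation}\label{om}
0\le\omega(x)\le\min\{1,a/|x|\}\,,\qquad|\nabla\omega(x)|\le\omega(x)/|x|\,.
\end{equation}

\subsection{Main Theorem}

Set $\ell=|\ln a^3\rho|$ and
\begin{equation}
\fLY(\beta,\rho)=f_0(\beta,\rho)+4\pi a\big(2\rho^2-\rho_0^2\big)-\frac{16\sqrt\pi}3\,T\,(a\rho_0)^{3/2}\,.
\end{equation}

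\begin{thm}[Free energy of the dilute Bose gas to second order]\label{T1}
There is a universal number $r$ with the following property. For every $C_0>0$ there is a $C>0$ such that
\begin{equation}\label{main}
\big|f(\beta,\rho)-\fLY(\beta,\rho)\big|\le C\,(a\rho)^2(T+a\rho)^{1/2}\,\ell^{\,r}
\end{equation}
whenever $R_0\le C_0a$, $0<T\le C_0\rho^{2/3}$ and $a^3\rho\le1/C$. If $T\ge a\rho$, the upper bound on $f$ holds with $r=1$.
\end{thm}

\noindent{\bf Remarks.}
\begin{itemize}
\item[1.] The theorem shows that (\ref{first}) holds with $\alpha=1/2$, uniformly in the temperature, and gives the corresponding upper bound. No larger $\alpha$ is possible, since for fixed $T\rho^{-2/3}$ with $\rho_0>0$ the Lee--Yang term is negative and exactly of this order.

\item[2.] The Lee--Yang term dominates the error whenever $(\rho_0/\rho)^3\gg\ell^{2r}a\rho/T$. Up to logarithms, it is thus established for all temperatures between $a\rho$ and any fixed fraction of the critical temperature. The bound (\ref{main}) also holds at and above the critical temperature.

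\item[3.] By (\ref{lhy}), the error in (\ref{main}) is optimal as $T\to0$, apart from the logarithms. For $T\sim\rho^{2/3}$ the next term is expected to be of order $(a\rho)^2T^{1/2}\ell$ \cite{BOS}. We do not identify that term, and we have not optimized $r$. For $T\lesssim a\rho$, the results of \cite{HHNST,HHST,FGJMOT} are more precise than ours, under their hypotheses on $v$.

\item[4.] The proof neither assumes nor establishes condensation in the interacting gas. Long-range order is used only in an auxiliary classical model.
\end{itemize}

The lower bound is proved in Subsections \ref{s:units}--\ref{s:low}, and the upper bound in Subsections \ref{s:thin}--\ref{s:up}. Very low temperatures are treated in Subsection \ref{s:unif}. Each subsection opens with a statement of its purpose.

\numberwithin{equation}{subsection}

\section{Proof of Theorem~\ref{T1}}

Constants $C$ depend only on $C_0$. We always assume that $a^3\rho$ is small, and that $L$ is large depending on all other parameters. Sums over momenta run over $\frac{2\pi}L\Z^3$ unless stated otherwise. We write $a_p$ and $a_y$ for annihilation operators in momentum and position space, $\dG$ for second quantization, and $\dT=\dG(p^2)$.

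The relative entropy $S(\cdot,\cdot)$ does not increase under channels, which include measurements and preparations of states \cite{ohya}. We shall also need the function $h(t)=\ln(1+t)-t$ on $[0,\infty)$. It satisfies $-t\le h'(t)\le0$ and
\begin{equation}\label{hint}
\half\int_{\R^3}h(m^2/p^2)\dq=-\frac{m^3}{12\pi}\,.\tag{$*$}
\end{equation}

\subsection{Units and Reduction to Bounded Potentials}\label{s:units}

We begin by fixing the setting for the lower bound. Replacing $v$ by $\min\{v,n\}$ lowers the free energy. By monotone convergence in (\ref{scat}), the scattering lengths of these potentials tend to $a$ as $n\to\infty$. Our constants depend on $v$ only through $C_0$, so we may assume that $v$ is bounded.

Until the end of Subsection \ref{s:low} we assume that $T\ge a\rho\,\ell^{r_1}$, where the universal number $r_1$ will be chosen large. The theorem is invariant under a change of the unit of length. We use this to arrange that
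\[
\beta=100\,\ell\,,\qquad\text{and we put}\qquad M=\beta^3(1+\rho)\,.
\]
Since $\rho\ge(C_0\beta)^{-3/2}$ and $a\rho^{1/3}=e^{-\ell/3}$, we then have
\begin{equation}\label{par}
e^{-\beta/300}\le aM\le C\beta^{9/2}a\rho\le C\beta^{4-r_1}\,,\qquad\beta|\mu_0|\le C\,.
\end{equation}
The notation $x\lesssim y$ means that $x\le C\beta^{r'}y$ for some universal $r'$. The lower bound in (\ref{main}) will follow once we show that
\begin{equation}\label{goal}
\fLY-f\lesssim(aM)^2\,.
\end{equation}

\subsection{A Dyson Lemma on the Lattice}

In this subsection we replace $v$ by an on-site interaction of strength $4\pi a$. Let $L$ be an even integer and $\dL=\Lambda\cap\Z^3$.

Let $\hat e:\R^3\to[0,1]$ be the Fourier transform of Meyer's scaling function \cite{meyer}. It is smooth and even, equals $1$ for $|p|\le2$, vanishes for $|p|\ge8$, and satisfies $\sum_{G\in2\pi\Z^3}\hat e(p+G)^2=1$. The functions
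\[
e_x(y)=|\Lambda|^{-1}\sum_p\hat e(p)e^{ip(y-x)}\,,\qquad x\in\dL\,,
\]
are real and orthonormal, and $\sum_x|e_x(y)|\le C$. Put $b_x=a(e_x)$ and $n_x=b_x^\dagger b_x$. Let $\Nn_>$ be the number of particles with $|p|\ge1/2$. The span of the $e_x$ contains all plane waves with $|p|\le2$, and hence
\begin{equation}\label{rest}
0\le\Nn-\sum_xn_x\le\Nn_>\,.
\end{equation}

\begin{lem}\label{dyson}
There is an $\eta$ with $0\le\eta\le Ca^2M^2$ such that
\[
\dH\ge\dG(\eps)+\tfrac1{20}\Nn_>+4\pi a\sum_{x\in\dL}\min\big\{n_x(n_x-1),\,M(n_x+3)\big\}-Ca^2M^2|\Lambda|-Ca^4\Nn\,,
\]
where $\eps(p)=(1-\eta)p^2$ for $|p|<1/2$, and $\eps(p)=|p|^{1/2}/10$ otherwise.
\end{lem}

\begin{proof}
{\it Step 1: Test operators.} Let $\theta(n)=\min\{1,2M/n\}$ and $D_x=b_x^2\,\theta(n_x)$. In the occupation number basis one checks that $\|D_x\|\le2M$, $\|[b_x,D_x]\|\le CM$, and
\begin{align}\nonumber
D_x^\dagger b_x^2+b_x^{\dagger2}D_x-D_x^\dagger D_x&=(2\theta-\theta^2)(n_x)\,n_x(n_x-1)\\
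&\ge\min\{n_x(n_x-1),M(n_x+3)\}\,.\label{hub}
\end{align}
Put $D(y)=\sum_xe_x(y)D_x$. Then $\|D(y)\|\le CM$ and $\int D(y)^\dagger D(y)\,dy=\sum_xD_x^\dagger D_x$.

The function $g=\half v\phi_v$ is bounded and non-negative. Its Fourier transform satisfies $|\hat g|\le\hat g(0)=4\pi a$ and $|\hat g(p)-4\pi a|\le Ca^3p^2$. By (\ref{scat}),
\begin{equation}\label{born}
\half\int v\phi_v^2+\int\frac{\hat g(p)^2}{p^2}\dq=4\pi a\,.
\end{equation}
Let $\Psi$ be a unit vector with finitely many particles and finite kinetic energy, and let $\langle\cdot\rangle$ denote expectation in $\Psi$. We expand the square in
\[
\half\iint v(y-y')\,\big\|\big(a_ya_{y'}-\phi_v(y-y')D(y)\big)\Psi\big\|^2dy\,dy'\ge0\,.
\]
With $B_p=|\Lambda|^{-1/2}\int e^{-ipy}a_y^\dagger D(y)\,dy$, this gives
\begin{equation}\label{sq}
\langle\dH-\dT\rangle\ge2\re\sum_p\hat g(p)\langle B_p\Psi,a_p\Psi\rangle-\Big(\half\int v\phi_v^2\Big)\sum_x\|D_x\Psi\|^2\,.
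\end{equation}
Choose a smooth radial $\chi:\R^3\to[0,1]$ with $\chi=1$ for $|p|\le20$ and $\chi=0$ for $|p|\ge30$. We split $\hat g=(1-\chi)\hat g+\chi\hat g$.

{\it Step 2: High momenta.} For $|p|\ge20$ let $\tau(p)=p^2-|p|^{1/2}$ and $\kappa=(1-\chi)^2\hat g^2/\tau$. For $|p|<20$ let $\tau=\kappa=0$. By the Schwarz inequality, the contribution of $(1-\chi)\hat g$ to (\ref{sq}) is at least $-\langle\dG(\tau)+\sum_p\kappa(p)B_p^\dagger B_p\rangle$. Normal ordering the $a_y$ gives
\begin{equation}\label{norm}
\sum_p\kappa(p)B_p^\dagger B_p=\frac1{|\Lambda|}\sum_p\kappa(p)\sum_xD_x^\dagger D_x+\sum_{x,x'}D_x^\dagger\,\dG(e_{x'}\kappa e_x)\,D_{x'}\,.
\end{equation}
In the last term, $\kappa$ acts as a Fourier multiplier and $e_x$ as a multiplication operator. We have $\tau^{-1}\le p^{-2}+2|p|^{-7/2}$ for $|p|\ge20$, and $g\in L^2$. Hence, for large $L$,
\begin{equation}\label{kap}
|\Lambda|^{-1}\sum_p\kappa(p)\le\int\hat g^2p^{-2}\dq+Ca^2\,.
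\end{equation}

The operator $e_{x'}\kappa e_x$ involves only momenta $|p|>12$, whereas the $D_x$ act on the Fock space $\Ff_<$ of the modes $|p|<8$. The last term in (\ref{norm}) is therefore a sum, over the particles with $|p|>12$, of copies of the following operator on $\Ff_<\otimes L^2(\Lambda)$:
\[
\sum_{x,x'}D_x^\dagger D_{x'}\otimes e_{x'}\kappa e_x=D(\cdot)\,\kappa\,D(\cdot)^\dagger+\sum_x[D_x^\dagger,D_x]\otimes e_x\kappa e_x\,.
\]
Here we used that $D_x^\dagger$ and $D_{x'}$ commute for $x\ne x'$. Since $0\le\kappa\le Ca^2$, this operator is bounded by $Ca^2M^2$. The last term in (\ref{norm}) is thus at most $Ca^2M^2\Nn_>$.

{\it Step 3: Low momenta.} For a function $s(p,q)$ put
\[
Q[s]=|\Lambda|^{-1}\sum_{x\in\dL}\sum_{p,q}s(p,q)e^{i(p+q)x}\langle D_x\Psi,a_pa_q\Psi\rangle\,.
\]
The contribution of $\chi\hat g$ to (\ref{sq}) is $2\re Q[\hat e(p+q)\chi(p)\hat g(p)]$, while $Q[\hat e(p)\hat e(q)]=\sum_x\langle D_x^\dagger b_x^2\rangle$.

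Let $s\in C_c^\infty(\R^6)$, and let $w_1,w_2$ be bounded functions supported in $|p|\le40$, with $|w_2|\le C$. We claim that
\begin{equation}\label{bil}
\big|Q[s(p,q)w_1(p)w_2(q)]\big|\le C_sM\,\langle\dG(|w_1|^2)\rangle^{1/2}\,\langle\dG(|w_2|^2)+|\Lambda|\rangle^{1/2}\,.
\end{equation}
Since $s$ is the Fourier transform of an integrable function, it suffices to prove this for $s=e^{ipy+iqy'}$, uniformly in $y$ and $y'$. Put $c_i(y)=|\Lambda|^{-1/2}\sum_pw_i(p)e^{ipy}a_p$. The left side is then at most
\[
\sum_x\|c_1(x+y)\Psi\|\,\|c_2(x+y')^\dagger D_x\Psi\|\,.
\]
Plancherel's identity on $\dL$ and the support condition give $\sum_x\|c_i(x+y)\Psi\|^2\le C\langle\dG(|w_i|^2)\rangle$. Moreover $[c_2,c_2^\dagger]\le C$ and $[c_2,D_x]=[c_2,b_x^\dagger][b_x,D_x]$, so that $\|c_2^\dagger D_x\Psi\|\le CM(\|c_2\Psi\|+1)$. This proves (\ref{bil}).

Now write
\[
\hat e(p+q)\chi(p)\hat g(p)=4\pi a\,\hat e(p)\hat e(q)+4\pi a\,s_0(p,q)+\hat e(p+q)\chi(p)\big(\hat g(p)-4\pi a\big)\,,
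\]
where $s_0=\hat e(p+q)\chi(p)-\hat e(p)\hat e(q)$. The function $s_0$ vanishes if $p=0$, and also if $q=0$. Hence $s_0=\sum_iq_is_i=\sum_ip_is_i'$ with $s_i,s_i'\in C_c^\infty$. It also vanishes if $|p|,|q|\le1$. Let $\vartheta$ be smooth, equal to $1$ for $|p|\le1/2$ and to $0$ for $|p|\ge1$. Then
\[
s_0=\sum_is_i\,(1-\vartheta(p))\,q_i+\sum_is_i'\,\vartheta(p)\,p_i\,(1-\vartheta(q))\,.
\]
Put $\dT_1=\dG(\min\{p^2,1\})$. By (\ref{bil}), and since $Q$ is symmetric in $p$ and $q$,
\[
8\pi a|Q[s_0]|\le CaM\langle\Nn_>\rangle^{1/2}\langle\dT_1+|\Lambda|\rangle^{1/2}\le\tfrac1{20}\langle\Nn_>\rangle+Ca^2M^2\langle\dT_1+|\Lambda|\rangle\,.
\]
Again by (\ref{bil}), the term containing $\hat g-4\pi a$ contributes at most
\[
Ca^3M\langle\dT_1\rangle^{1/2}\langle\Nn+|\Lambda|\rangle^{1/2}\le a^2M^2\langle\dT_1\rangle+Ca^4\langle\Nn+|\Lambda|\rangle\,.
\]

{\it Step 4: Conclusion.} By (\ref{born}) and (\ref{kap}), the total coefficient of $-\sum_xD_x^\dagger D_x$ is at most $4\pi a+Ca^2$. Using (\ref{hub}) and $\|D_x\|\le2M$, we obtain the interaction term in the lemma. The remaining kinetic energy is $p^2-\tau(p)$. It equals $p^2$ for $|p|<1/2$, and it is at least $|p|^{1/2}/3\ge\eps(p)+0.16$ otherwise. As $aM$ is small, it absorbs the error terms $\Nn_>$ and $\dT_1$ and leaves $\dG(\eps)+\frac1{20}\Nn_>$.
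\end{proof}

\subsection{Coherent States}

We now bound the free energy by that of a classical field on $\dL$. Fourier multipliers on $\dL$ are functions of $p\in[-\pi,\pi)^3$. Let $E(p)=2\sum_i(1-\cos p_i)$ be the symbol of minus the lattice Laplacian.

Fix $\mu_1<\mu_0$ with $\beta|\mu_1|\le C$. We let $\mu_1\to\mu_0$ after $L\to\infty$. Put
\[
\beta'=(1-\eta)\beta\,,\qquad X(p)=\beta'E(p)-\beta\mu_1\le C\beta\,.
\]
Let $\Gamma_0$ be the Gibbs state of $\dG(\eps-\mu_1)$, let $p_\eps$ be its pressure, and let $n(p)$ be its occupation numbers. Its restriction to the modes $b_x$ is quasi-free, with occupation numbers
\[
\tilde n(p)=\sum_{G\in2\pi\Z^3}\hat e(p+G)^2\,n(p+G)\,.
\]
For $|q|<1/2$ we have $n(q)\le1/X(q)$, because $q^2\ge E(q)$. For $|q|\ge1/2$ we have $n(q)\le2e^{-\beta/15}\le1/X(q)$. Since $X$ is periodic, it follows that $\tilde n\le1/X$.

To a state $\Gamma$ we associate a probability measure $P_\Gamma$ on fields $\varphi:\dL\to\C$. We take the Husimi distribution (the coherent state expectation) of the restriction of $\Gamma$ to the modes $b_x$. To this field we add an independent complex Gaussian field with covariance $X^{-1}-\tilde n$. All complex Gaussian fields here are centered and invariant under phase rotations.

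The map $\Gamma\mapsto P_\Gamma$ is a channel. The Husimi distribution of $\Gamma_0$ is Gaussian with covariance $1+\tilde n$. Therefore
\begin{equation}\label{dp}
S(\Gamma,\Gamma_0)\ge S(P_\Gamma,P_0)\,,
\end{equation}
where $P_0$ is Gaussian with covariance $A^{-1}=1+X^{-1}$. Note that $A\ge E/13\ge p^2/C$.

Let $c$ be the variance of $\varphi_x$ under $P_0$. Put $\rho_T=\Tr n_x\Gamma_0$ and $c_0=c-\rho_T$. For large $L$ we have $1\le c_0\le c\le2$. The added noise has variance $c_0-1$ at each site. Consequently, the $P_\Gamma$-expectation of a function of $t=|\varphi_x|^2$ equals the $\Gamma$-expectation of a function of $n_x$, and this correspondence preserves order. A direct computation shows that
\[
t-c_0\ \longmapsto\ n_x\,,\qquad t^2-4c_0t+2c_0^2\ \longmapsto\ n_x(n_x-1)\,.
\]
The image of $\min\{t^2,Mt\}-4c_0t+2c_0^2$ is therefore at most $\min\{n_x(n_x-1),M(n_x+3)\}$.

Put $\nu=8\pi a(\rho_0+2\rho_T)$, and define
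\begin{equation}\label{defU}
U(t)=\min\{t^2,Mt\}-4ct+2c^2-2\rho_0(t-c)\,.
\end{equation}
Then
\[
4\pi a\big(\min\{t^2,Mt\}-4c_0t+2c_0^2\big)-\nu(t-c_0)=4\pi a\,U(t)-8\pi a\rho_T(\rho_T+\rho_0)\,.
\]
We apply Lemma \ref{dyson} to the Gibbs state $\Gamma$ of $H_N$, where $N=\rho|\Lambda|+O(1)$. We use the identity
\[
\Tr\dG(\eps)\Gamma-TS(\Gamma)=\mu_1N-p_\eps|\Lambda|+TS(\Gamma,\Gamma_0)\,.
\]
Since $\nu\le1/20$, (\ref{rest}) gives $\frac1{20}\Nn_>\ge\nu\Nn-\nu\sum_xn_x$. By (\ref{dp}) and the classical Gibbs variational principle,
\begin{equation}\label{red}
f\ge\limsup_{L\to\infty}\Big[(\mu_1+\nu)\rho-p_\eps-8\pi a\rho_T(\rho_T+\rho_0)-\frac{\ln\Zz}{\beta|\Lambda|}\Big]-Ca^2M^2\,,
\end{equation}
where
\[
\Zz=\int\exp\Big(-\lambda\sum_xU(|\varphi_x|^2)\Big)\,dP_0\,,\qquad\lambda=4\pi a\beta\,.
\]

The next three subsections prove the following bound on $\Zz$.

\begin{lem}\label{class}
There is a universal $r_2\ge0$ such that, with $k^2=\beta^{r_2}\lambda M$ and for $r_1$ large enough,
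\[
\liminf_{L\to\infty}\frac{-\ln\Zz}{|\Lambda|}\ge-\lambda\rho_0^2-\frac1{12\pi}\Big(\frac{4\lambda\rho_0}{\beta'}\Big)^{3/2}-Ck^4\,.
\]
\end{lem}

Given $r_2$, we choose $r_1$ so large that $k\le1$, which is possible by (\ref{par}). Also by (\ref{par}), $k^4\ge e^{-\beta}$. The powers of $\beta$ hidden in $\lesssim$ in the proof of the lemma will not depend on $r_1$ or $r_2$.

\subsection{Infrared Bound}

Here we show that the classical field is close to a constant, and we fix that constant. Let $P$ be the Gibbs measure associated with $\Zz$.

We use Gaussian domination \cite{FSS}, in the following form. Let $L$ be even and let $\mathfrak m$ be a finite measure on $\C$. For the probability measure proportional to $e^{-\beta'\langle\xi,E\xi\rangle}\prod_x\mathfrak m(d\xi_x)$, and for any $J:\dL\to\C$ with $\sum_xJ_x=0$,
\begin{equation}\label{gd}
\E\,e^{2\re\langle J,\xi\rangle}\le e^{\langle J,(\beta'E)^{-1}J\rangle}\,.
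\end{equation}
Under $P_0$ we can write $\varphi=\xi+\xi'$, with independent Gaussian fields of covariances $X^{-1}$ and $1$. Weight their joint law by $\exp(-\lambda\sum_xU(|\varphi_x|^2))$. The $\xi'_x$ can be integrated out site by site, so the law of $\xi$ is of the form covered by (\ref{gd}). The weight does not change the conditional mean of $\xi$ given $\varphi$, which is $(1+X)^{-1}\varphi$. By Jensen's inequality and $X\le C\beta$, we conclude that
\begin{equation}\label{gd2}
\int e^{2\re\langle J,\varphi\rangle}dP\le e^{C\beta\langle J,E^{-1}J\rangle}\qquad\text{if }\textstyle\sum_xJ_x=0\,.
\end{equation}

Write $\varphi=z+\psi$, where $z$ is the average of $\varphi$ over $\dL$. Split $\psi=\psi^<+\psi^>$ into the parts with momenta $0<|p|\le k$ and $|p|>k$. We have $|\Lambda|^{-1}\sum_{0<|p|\le k}E(p)^{-1}\le Ck$, and the sum over all $p\ne0$ is bounded by $C$. Thus (\ref{gd2}) shows that, for a suitable $C$, the quantity
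\begin{equation}\label{tails}
\frac1{|\Lambda|}\sum_x\Big(\exp\frac{|\psi_x^<|^2}{C\beta k}+\exp\frac{|\psi_x^>|^2}{C\beta}\Big)
\end{equation}
has expectation at most $4$.

Since $\min\{t^2,Mt\}\ge Mt/4-M^2/64$ and $4c+2\rho_0\le M/8$, we have $U(t)\ge Mt/8-M^2/64$. Hence $\sum_xU(|\varphi_x|^2)\ge0$ whenever $|z|^2>M/4$. If this event has $P$-probability at least $1/2$, then $\Zz\le2$, and the bound of Lemma \ref{class} holds trivially. We may therefore assume the contrary.

Under $P_0$ the variables $z$ and $\psi$ are independent. Let $\Zz(z)$ be the partition function at fixed $z$, in which only $\psi$ is integrated. Under $P$, the variable $z$ has density $\Zz(z)/\Zz$ with respect to its Gaussian law. The event $\Zz(z)<\Zz/8$ thus has probability at most $1/8$. By Markov's inequality, there is a $z$ such that
\begin{itemize}
\item $|z|^2\le M/4$ and $\Zz\le8\Zz(z)$;
\item under the conditional law $P_z$ of $\psi$, the expectation of (\ref{tails}) is at most $32$.
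\end{itemize}
We fix such a $z$. By phase invariance we may take $z\ge0$. It remains to bound $\Zz(z)$.

\subsection{The Bogoliubov Term}

We next extract the quadratic part of the interaction, which produces the Lee--Yang term. Write $\psi=\psi_1+i\psi_2$, and put
\[
m^2=4\lambda z^2\le k^2\,,\qquad\delta=z^2-\rho_0\,.
\]
Let $Y=Y_1+iY_2$ be the Gaussian field with vanishing average whose density is proportional to
\[
\exp\big(-\langle Y_1,(A+m^2)Y_1\rangle-\langle Y_2,AY_2\rangle\big)\,.
\]
Let $|\Lambda|\Ss$ be the relative entropy of $P_z$ with respect to the law of $Y$. From now on $\langle F\rangle$ denotes the expectation of the lattice average of a random field $F$, with $\psi$ distributed according to $P_z$. We also put $\|F\|_s=\langle|F|^s\rangle^{1/s}$. By the definition of the relative entropy,
\begin{equation}\label{ident}
-\frac{\ln\Zz(z)}{|\Lambda|}=\Ss+\frac1{2|\Lambda|}\sum_{p\ne0}\ln\Big(1+\frac{m^2}{A(p)}\Big)-m^2\langle\psi_1^2\rangle+\lambda\langle U(|z+\psi|^2)\rangle\,.
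\end{equation}

Let $\widetilde U$ be defined as in (\ref{defU}), with $\min\{t^2,Mt\}$ replaced by $t^2$. The two functions differ only if $|z+\psi|^2>M$, and then $|\psi|^2>M/4\ge z^2$. By the bound on (\ref{tails}), and since $M\ge\beta^3$,
\begin{equation}\label{trunc}
\langle\widetilde U-U\rangle\le16\,\big\langle|\psi|^4\,1_{|\psi|^2>M/4}\big\rangle\le e^{-\beta}\le k^4\,.
\end{equation}

Let $c_i$ be the variance of $Y_i(x)$, and put $d_i=c/2-c_i\ge0$. Then $d_2\to0$ as $L\to\infty$. Since $A\ge p^2/C$, we also have $d_1-d_2\le Cm$. Hence $d_1,d_2\le Ck$. We denote Wick ordering with respect to $Y$ by
\[
\wick F=\exp\big(-\half(c_1\partial_1^2+c_2\partial_2^2)\big)F\,,
\]
and we put
\[
q_i=\langle\wick{\psi_i^2}\rangle\,,\qquad I_3=\langle\wick{\psi_1|\psi|^2}\rangle\,,\qquad I_4=\langle\wick{|\psi|^4}\rangle\,.
\]
For $W=|\varphi|^4-2\rho_0|\varphi|^2$ we have
\[
\widetilde U(|\varphi|^2)=e^{-\frac c4(\partial_1^2+\partial_2^2)}W=\wick{e^{-\frac12(d_1\partial_1^2+d_2\partial_2^2)}W}\,.
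\]
At $\varphi=z+\psi$ we have $W=(\delta+2z\psi_1+|\psi|^2)^2-\rho_0^2$. As $\psi$ has vanishing average,
\begin{align*}
\langle\wick W\rangle&=\delta^2-\rho_0^2+4z^2q_1+2\delta(q_1+q_2)+4zI_3+I_4\,,\\
\langle\wick{\partial_1^2W}\rangle&=8z^2+4\delta+12q_1+4q_2\,,\qquad
\langle\wick{\partial_2^2W}\rangle=4\delta+4q_1+12q_2\,.
\end{align*}
The fourth derivatives of $W$ are constants, and $q_1-d_1=\langle\psi_1^2\rangle-c/2$. The Schwarz inequality therefore gives
\[
\langle\widetilde U\rangle\ge\half\delta^2-\rho_0^2+4z^2\big(\langle\psi_1^2\rangle-c/2\big)+4zI_3+I_4-C(q_1^2+q_2^2+k^2)\,.
\]

When we insert this in (\ref{ident}), the terms $m^2\langle\psi_1^2\rangle$ cancel. The logarithms combine with $-m^2c/2$ to a Riemann sum for $\half\int_{[-\pi,\pi)^3}h(m^2/A)\dq$. It converges uniformly in $m\le k$, because $\mu_1<0$. We have $A^{-1}\le(\beta'p^2)^{-1}+C$. By (\ref{hint}) and the properties of $h$, the integral is at least
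\[
-\frac1{12\pi}\Big(\frac{m^2}{\beta'}\Big)^{3/2}-Cm^4\ge-\frac1{12\pi}\Big(\frac{4\lambda\rho_0}{\beta'}\Big)^{3/2}-C\lambda^{3/2}M^{1/2}|\delta|-Ck^4\,.
\]
The term containing $|\delta|$ is bounded by $\half\lambda\delta^2+C\lambda^2M$. Using $4\lambda z=2\sqrt\lambda\,m$, we arrive at
\begin{align}\nonumber
-\frac{\ln\Zz(z)}{|\Lambda|}\ge{}&-\lambda\rho_0^2-\frac1{12\pi}\Big(\frac{4\lambda\rho_0}{\beta'}\Big)^{3/2}-Ck^4\\
&+\Ss+2\sqrt\lambda\,mI_3+\lambda I_4-C\lambda(q_1^2+q_2^2)\,.\label{bog}
\end{align}

\subsection{Cubic and Quartic Terms}

We now show that $\Ss$ controls the last three terms in (\ref{bog}). Put $\sigma=k^2+\Ss/k^2$, and note that $k\le k^{1/2}\le\sigma^{1/4}$ and $k\le\sigma^{1/2}$. We shall prove that
\begin{equation}\label{rem}
|q_i|\lesssim\sigma^{1/2}\,,\qquad-I_4\lesssim\sigma\,,\qquad m|I_3|\lesssim k\sigma\,.
\end{equation}

Talagrand's inequality \cite{Tal} states the following. Let $\gamma$ be a Gaussian measure with density proportional to $e^{-\langle y,By\rangle}$. Then any probability measure $\gamma'$ can be coupled with $\gamma$ in such a way that the difference $Z$ satisfies $\E\langle Z,BZ\rangle\le S(\gamma',\gamma)$. We can thus write $\psi=Y+Z$, with $\|\nabla Z\|_2^2+m^2\|Z_1\|_2^2\le C\Ss$. Here $\nabla$ is the lattice gradient. We claim that
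\begin{equation}\label{Zb}
\|\nabla Z\|_2+m\|Z_1\|_2\lesssim k\sigma^{1/2}\,,\qquad\|Z\|_4+\|Z\|_8^2\lesssim\sigma^{1/4}\,.
\end{equation}
Only the second bound needs proof. The expectation of (\ref{tails}) is bounded for $\psi$, and for $Y$ since $A\ge p^2/C$. It is therefore bounded for $Z$ as well, with a larger $C$. This gives $\|Z^<\|_8\lesssim k^{1/2}$. For $s=4$ and $s=8$ we distinguish whether $|Z^>|^2\le\beta^3$ or not, and obtain
\[
\|Z^>\|_s^s\lesssim\|Z^>\|_2^2+e^{-\beta}\lesssim\Ss/k^2+k^2=\sigma\,.
\]
This proves (\ref{Zb}).

The spectral densities of $Y_1$ and $Y_2$ vanish at $p=0$. For $p\neq0$ they are bounded by $C(p^2+m^2)^{-1}$ and $Cp^{-2}$, respectively. We use the elementary estimate
\begin{equation}\label{conv}
|\Lambda|^{-1}\sum_{q\ne0,p}E(q)^{-1}E(p-q)^{-1}\le C(|p|+1/L)^{-1}\,,
\end{equation}
where the sum is over lattice momenta. By Wick's theorem, the right side bounds the spectral density of $\wick{Y_iY_{i'}}$, up to a constant. We also use that the $L^4$ norm of a Gaussian polynomial of degree at most two is bounded by a constant times its $L^2$ norm \cite[Thm.~5.10]{janson}.

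Let $F$ be a Wick monomial in $Y$ of degree $j\in\{1,2\}$, and put $G=(E+k^2)^{-1}F$. Summing the spectral densities, and using $\ln(1/k)\le\beta$, we find
\[
\|\nabla G\|_4\lesssim k^{j/2-1}\,,\qquad k^2\|G\|_4\lesssim k^{j/2}\,.
\]
Let $V$ be a monomial in $Z_1,Z_2$ of degree $n\in\{1,2,3\}$. Summation by parts gives $\langle FV\rangle=\langle\nabla G\cdot\nabla V\rangle+k^2\langle GV\rangle$. The Leibniz rule, H\"older's inequality and (\ref{Zb}) then yield
\begin{equation}\label{gen}
|\langle FV\rangle|\lesssim k^{j/2}\big(\sigma^{\theta_n}+\|V\|_{4/3}\big)\,,\qquad\theta_1=\tfrac12\,,\quad\theta_2=\theta_3=\tfrac34\,.
\end{equation}
Moreover $\|V\|_{4/3}\lesssim\sigma^{n/4}$.

We expand the Wick polynomials in $\psi=Y+Z$ in powers of $Z$. The coefficients are Wick polynomials in $Y$, and the terms without $Z$ have zero expectation.

{\it Quadratic terms.} We have $q_i=2\langle Y_iZ_i\rangle+\langle Z_i^2\rangle$. This is $\lesssim\sigma^{1/2}$ in absolute value, by (\ref{gen}) and (\ref{Zb}).

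{\it Quartic term.} The term $\langle|Z|^4\rangle$ is non-negative. By (\ref{gen}), the terms with $(j,n)=(2,2)$ and $(1,3)$ are $\lesssim\sigma$. There remain terms $\langle FZ_i\rangle$ with $F$ a Wick monomial of degree three. Since $Z$ has vanishing average, they are bounded by $\|E^{-1/2}F\|_2\|\nabla Z\|_2$, where $E^{-1/2}$ acts on the non-zero modes. By (\ref{conv}),
\[
\|E^{-1/2}F\|_2^2\le C|\Lambda|^{-1}\sum_p(|p|+1/L)^{-2}\le C\,.
\]
These terms are therefore $\lesssim k\sigma^{1/2}\le\sigma$.

{\it Cubic term.} We may assume that $m>0$. We have
\begin{align*}
I_3={}&\big\langle\big(3\wick{Y_1^2}+\wick{Y_2^2}\big)Z_1+3Y_1Z_1^2+2Y_2Z_1Z_2+Z_1|Z|^2\big\rangle\\
&+\big\langle2Y_1Y_2Z_2+Y_1Z_2^2\big\rangle\,.
\end{align*}
Every term in the first line contains a factor $Z_1$. By (\ref{Zb}),
\[
m\|Z_1\|_{4/3}\lesssim k\sigma^{1/2}\,,\qquad m\|Z_1Z_i\|_{4/3}\lesssim k\sigma^{3/4}\,,\qquad m\|Z_1|Z|^2\|_1\lesssim k\sigma\,.
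\]
Together with (\ref{gen}) and $m\le k$, this shows that $m$ times the first line is $\lesssim k\sigma$ in absolute value.

In the second line we use that $Y_1$ is massive. By (\ref{conv}),
\[
\|E^{-1/2}(Y_1Y_2)\|_2^2\le\frac C{|\Lambda|}\sum_{p\ne0}\frac1{(p^2+m^2)|p|}\le C\ln\frac2m\,,
\]
and similarly $\|\nabla E^{-1}Y_1\|_4^2\le C/m$. Since $m^2\ln(2/m)\lesssim k^2$, we obtain
\begin{align*}
m|\langle Y_1Y_2Z_2\rangle|&\lesssim k\|\nabla Z\|_2\lesssim k\sigma\,,\\
m|\langle Y_1Z_2^2\rangle|&\lesssim m^{1/2}\|Z\|_4\|\nabla Z\|_2\lesssim k\sigma\,.
\end{align*}
This completes the proof of (\ref{rem}).

Since $\lambda\le\sqrt\lambda\,k$, the second line of (\ref{bog}) is at least $\Ss-C\beta^{r_3}\sqrt\lambda\,k\sigma$, where $r_3$ is universal and independent of $r_2$. We choose $r_2=2r_3+2$. Then $\sqrt\lambda\le\beta^{-r_3-1}k$, and the second line is at least
\[
\Ss-C\beta^{-1}(k^4+\Ss)\ge-k^4\,.
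\]
As $\Zz\le8\Zz(z)$, Lemma \ref{class} is proved.\hfill$\square$

\subsection{Final Lower Bound}\label{s:low}

It remains to insert Lemma \ref{class} into (\ref{red}). Let $L\to\infty$ and then $\mu_1\to\mu_0$. For $|p|<1/2$, the dispersion $\eps$ differs from $p^2$ by the factor $1-\eta$. The modes $|p|\ge1/2$ contribute $O(e^{-\beta/15})$ to the pressure and to the density. By (\ref{par}), in the limit,
\[
\mu_1\rho-p_\eps=f_0+O(a^2M^2)\,,\qquad\rho_T=\rho-\rho_0+O(a^2M^2)\,.
\]
For $\rho_T=\rho-\rho_0$ one has
\[
\nu\rho-8\pi a\rho_T(\rho_T+\rho_0)-4\pi a\rho_0^2=4\pi a(2\rho^2-\rho_0^2)\,.
\]
Finally,
\[
\frac1{12\pi\beta}\Big(\frac{4\lambda\rho_0}{\beta'}\Big)^{3/2}=\frac{16\sqrt\pi}3\,T\Big(\frac{a\rho_0}{1-\eta}\Big)^{3/2}\,,
\]
and $k^4\lesssim(aM)^2$ now that $r_2$ is fixed. This proves (\ref{goal}), and with it the lower bound in (\ref{main}) for $T\ge a\rho\,\ell^{r_1}$.

\subsection{Removing Close Pairs}\label{s:thin}

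We turn to the upper bound. In this subsection we show how to add short-range correlations to an arbitrary state at a small cost in entropy.

The potential $v$ is again general, and the symbols introduced for the lower bound are free for other use. We assume that $a\rho\le2T$, and we now choose units in which $\beta=1$. Then
\[
\rho\ge1/C\,,\qquad a\rho\le2\,,\qquad\ell/C\le\ln(1/a)\le\ell\,.
\]
Our aim is to show that $f\le\fLY+C\ell a^2\rho^2$.

Let $R=\sqrt a$, which exceeds $2R_0$. Let $\chi:\R^3\to[0,1]$ be a fixed smooth radial function, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. Put
\[
j(x)=1-\omega(x)\chi(x/R)^2\,,\qquad w(x)=\frac a{|x|}\big(1-\chi(x/R)^2\big)\,,\qquad u=-\Delta w\,.
\]
The function $u$ is smooth, supported in $R/2\le|x|\le R$, and bounded by $Ca/R^3$. In the weak sense, $-\Delta j+\half vj=u$. From (\ref{om}) we get
\begin{equation}\label{jb}
\int|u|\le Ca\,,\quad\int(1-j^2)\le Ca^2\,,\quad\int|\nabla j|\le Ca^{3/2}\,,\quad\frac{|\nabla j|^2}{1-j^2}\le C\,\frac{1_{|x|\le R}}{|x|^2}\,.
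\end{equation}

\begin{lem}\label{thin}
Let $\Gamma'$ be a state on $\Ff$ with $\Tr\dT\Gamma'\le C\rho^2|\Lambda|$. Suppose that its two- and three-particle densities satisfy $\rho^{(2)}\le C\rho^2$ and $\rho^{(3)}\le C\rho^3$. Then there is a state $\Gamma$ with $\Tr\Nn^2\Gamma\le\Tr\Nn^2\Gamma'$ such that
\begin{align}
0\le\Tr\Nn\Gamma'-\Tr\Nn\Gamma&\le Ca^2\rho^2|\Lambda|\,,\label{t1}\\
S(\Gamma')-S(\Gamma)&\le C\ell a^2\rho^2|\Lambda|\,,\label{t2}\\
\Tr\dH\Gamma-\Tr\dT\Gamma'&\le\iint(ju)(x-y)\,\rho^{(2)}(x,y)\,dx\,dy+Ca^2\rho^2|\Lambda|\,.\label{t3}
\end{align}
\end{lem}

\begin{proof}
Given $x_1,\dots,x_n$, put $j_{ik}=j(x_i-x_k)$. Form a random graph on $\{1,\dots,n\}$ by joining each pair $i,k$ independently with probability $1-j_{ik}^2$. For $I\subset\{1,\dots,n\}$, let $F_I\ge0$ be the square root of the probability that $I$ is the set of isolated vertices.

Since $\sum_IF_I^2=1$, the map $\Psi\mapsto(F_I\Psi)_I$ is an isometry. For symmetric $\Psi$, the function $F_I\Psi$ is symmetric in the variables in $I$ and in those outside $I$. Up to relabeling, it depends only on $|I|$. We thus obtain an isometry $\Ff\to\Ff\otimes\Ff$, in which the first factor holds the particles in $I$.

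Let $\Gamma$ and $\Gamma''$ be the two marginals of the image of $\Gamma'$. Particle $i$ is kept with probability $J_i^2$, where $J_i=\prod_{k\ne i}j_{ik}$. Since $1-J_i^2\le\sum_{k\ne i}(1-j_{ik}^2)$, (\ref{t1}) follows from (\ref{jb}).

In the following energy estimates it is enough to consider smooth $n$-particle functions $\Psi$. Indeed, by (\ref{jb}) and Hardy's inequality, the upper bounds we obtain are continuous in $H^1$, while the quantities being bounded are lower semicontinuous.

{\it Energy.} For $i\in I$, the function $F_I$ is $J_i$ times a factor independent of $x_i$. The squares of these factors sum to $1$ over all $I\ni i$. The energy of the particles that are kept is therefore at most
\[
\sum_i\int\Big(|\nabla_i(J_i\Psi)|^2+\half\sum_{k\ne i}v(x_i-x_k)J_i^2|\Psi|^2\Big)\,.
\]
Let $J_{i,k}$ and $J_{i,kl}$ be the product $J_i$ with the indicated factors omitted. We test the equation for $j_{ik}$, as a function of $x_i$, against $j_{ik}J_{i,k}^2|\Psi|^2$, and sum over $k$. This shows that the $i$-th term above equals
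\[
\int J_i^2|\nabla_i\Psi|^2+\int|\Psi|^2\Big(\sum_k(ju)(x_i-x_k)J_{i,k}^2-\sum_{k\ne l}j_{ik}j_{il}\,\nabla_ij_{ik}\cdot\nabla_ij_{il}\,J_{i,kl}^2\Big)\,.
\]
We use $J_i\le1$ and $0\le1-J_{i,k}^2\le\sum_{l\ne i,k}(1-j_{il}^2)$. This gives (\ref{t3}), with a three-body error per unit volume of at most
\[
C\rho^3\Big(\int|u|\int(1-j^2)+\Big(\int|\nabla j|\Big)^2\Big)\le Ca^3\rho^3\le Ca^2\rho^2\,.
\]

{\it Entropy.} By subadditivity, $S(\Gamma')\le S(\Gamma)+S(\Gamma'')$. To estimate $S(\Gamma'')$ we need a rough bound on its kinetic energy. Let $F_{\mathcal G}$ be the square root of the probability of the graph $\mathcal G$. Each $F_I$ is the Euclidean norm of a subfamily of the $F_{\mathcal G}$. By the independence of the edges,
\[
\sum_I|\nabla_iF_I|^2\le\sum_{\mathcal G}|\nabla_iF_{\mathcal G}|^2=\sum_{k\ne i}\frac{|\nabla_ij_{ik}|^2}{1-j_{ik}^2}\,.
\]
Moreover $\sum_I|\nabla_i(F_I\Psi)|^2=|\nabla_i\Psi|^2+|\Psi|^2\sum_I|\nabla_iF_I|^2$. Hence $\Tr\dT\Gamma''\le C\rho^2|\Lambda|$. Also $\Tr\Nn\Gamma''\le Ca^2\rho^2|\Lambda|$, by (\ref{t1}). With $s=5\ln(1/a)$, the Gibbs variational principle gives
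\[
S(\Gamma'')\le\Tr(a^2\dT+s\Nn)\Gamma''+\ln\Tr e^{-a^2\dT-s\Nn}\,.
\]
The last term is at most $2\sum_pe^{-a^2p^2-s}\le Ca^2|\Lambda|$. This proves (\ref{t2}).
\end{proof}

\subsection{The Trial State}

We now construct the state $\Gamma'$. Its low modes form a mixture of coherent states. Its high modes carry pair correlations that depend on the coherent state.

Let $K=\sqrt{2\ell}$, $m^2=16\pi a\rho_0$, and
\[
\gamma_2(p)=\frac1{e^{p^2-\mu_0}-1}\,,\qquad\gamma_1=\frac{\gamma_2}{1+m^2\gamma_2}\,,\qquad d=\half\int_{|p|\le K}(\gamma_2-\gamma_1)\dq\,.
\]
Let $\psi_1$ and $\psi_2$ be independent centered real Gaussian fields on $\Lambda$, whose covariances are the Fourier multipliers $\half\gamma_i(p)1_{0<|p|\le K}$. Put
\[
\varphi=\sqrt{\rho_0+d}+\psi_1+i\psi_2\,.
\]
The derivatives of $\varphi$ up to second order have variances bounded by $C$. The function $\Phi(x-y)=\E|\varphi(x)|^2|\varphi(y)|^2$ is even. It satisfies $\Phi\le\Phi(0)$, and its second derivatives are bounded by $C\rho^2$. The momenta $|p|>K$ contribute $O(a^2)$ to the density and to the free energy of the ideal gas. By Wick's theorem, for large $L$,
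\begin{equation}\label{mom}
\E|\varphi|^2=\rho+O(a^2)\,,\qquad\Phi(0)=2\rho^2-\rho_0^2-4\rho_0d-2d^2+O(a^2\rho)\,.
\end{equation}

Let $w_K$ be the function on $\Lambda$ with Fourier coefficients $\hat u(p)p^{-2}(1-\chi(p/6K))$. These vanish for $|p|\le3K$. Since $|\hat u|\le Ca$, and $\hat u$ decays rapidly for $|p|\ge1/R$, we have for large $L$
\begin{equation}\label{wK}
\|w_K\|_\infty\le1\,,\qquad\|w_K\|_2^2\le Ca^2\,,\qquad\|\nabla w_K\|_2^2\le\int_{\R^3}|\nabla w|^2+a^2\,.
\end{equation}
Moreover $|w_K-w|\le CaK$ for $|x|\le R$.

The symmetric kernel
\[
\alpha_\varphi(x,y)=-w_K(x-y)\varphi(x)\varphi(y)
\]
contains only momenta $|p|>K$ in each variable. Let $\Omega_\varphi$ be the centered pure quasi-free state of these modes with pairing function $\alpha_\varphi$. It is a product of squeezed vacua, in a basis that diagonalizes $\alpha_\varphi$. Its one-particle density matrix $\gamma_\varphi$ obeys $\gamma_\varphi(1+\gamma_\varphi)=\alpha_\varphi\alpha_\varphi^\dagger$, so that
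\begin{equation}\label{gam}
\gamma_\varphi\le\alpha_\varphi\alpha_\varphi^\dagger\,.
\end{equation}
Let $|\varphi\rangle$ be the coherent state of the modes $|p|\le K$ with amplitude $\varphi$. We define
\[
\Gamma'=\E\big[\,|\varphi\rangle\langle\varphi|\otimes|\Omega_\varphi\rangle\langle\Omega_\varphi|\,\big]\,,\qquad\Gamma_<=\E\,|\varphi\rangle\langle\varphi|\,.
\]

{\it Entropy and low modes.} The conditional entropy is concave \cite{ohya}, and it is non-negative on product states. Hence $S(\Gamma')\ge S(\Gamma_<)$.

In $\Gamma_<$ the zero mode is in a pure state. If $\gamma_1$ is replaced by $\gamma_2$, the state of the modes $0<|p|\le K$ becomes the ideal Gibbs state at chemical potential $\mu_0$. By monotonicity, the relative entropy of these two states is at most that of the corresponding Gaussian measures. The latter equals $\half\sum_{0<|p|\le K}(\ln(1+m^2\gamma_2)-m^2\gamma_1)$. Since $\mu_0=0$ unless $\rho_0=m=0$, we obtain for large $L$
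\begin{equation}\label{lowm}
\frac{\Tr\dT\Gamma_<-S(\Gamma')}{|\Lambda|}\le f_0+\half\int_{|p|\le K}\big(\ln(1+m^2\gamma_2)-m^2\gamma_1\big)\dq+Ca^2\,.
\end{equation}

{\it Kinetic energy of the high modes.} By (\ref{gam}), this energy per unit volume is at most
\[
\frac{\E\|\nabla_x\alpha_\varphi\|_2^2}{|\Lambda|}=\int_\Lambda\Big(|\nabla w_K|^2\Phi-\half w_K^2\Delta\Phi+w_K^2\,\E|\nabla\varphi(x)|^2|\varphi(0)|^2\Big)dx\,.
\]
Here we have integrated the cross term by parts. By (\ref{wK}), the right side is at most
\begin{equation}\label{highm}
\Phi(0)\int_{\R^3}|\nabla w|^2+Ca^2\rho^2\,.
\end{equation}

{\it Densities.} Also by (\ref{gam}),
\[
\gamma_\varphi(x,x)\le|\varphi(x)|^2\int w_K(x-y)^2|\varphi(y)|^2dy\,.
\]
Every $L^s$ norm of this random variable is thus bounded by $C_sa^2\rho^2\le C_s\rho$. In addition, $|\gamma_\varphi(x,y)|^2\le\gamma_\varphi(x,x)\gamma_\varphi(y,y)$ and $|\alpha_\varphi(x,y)|\le|\varphi(x)\varphi(y)|$. We apply Wick's theorem at fixed $\varphi$, and then H\"older's inequality. This gives $\rho^{(2)}\le C\rho^2$, $\rho^{(3)}\le C\rho^3$, and
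\begin{equation}\label{dens}
\frac{\Tr\Nn\Gamma'}{|\Lambda|}=\rho+O(a^2\rho^2)\,,\qquad\rho^{(2)}(x,0)=\Phi(x)\big(1-w_K(x)\big)^2+O(a^2\rho^3)\,.
\end{equation}
In particular, $\Gamma'$ satisfies the hypotheses of Lemma \ref{thin}.

\subsection{Final Upper Bound}\label{s:up}

We now add up the contributions to the free energy of the state $\Gamma$ given by Lemma \ref{thin}. For $|x|\le R$ we have $\Phi(x)=\Phi(0)+O(a\rho^2)$ and $w_K=w+O(aK)$. By (\ref{dens}), the double integral in (\ref{t3}), divided by $|\Lambda|$, is therefore
\[
\Phi(0)\int ju(1-w)^2+O(Ka^2\rho^2)\,.
\]
On the support of $u$ we have $j=1-a/|x|+w$, and both $a/|x|$ and $w$ are $O(\sqrt a)$. Hence $j(1-w)^2=1-a/|x|-w+O(a)$ there. Furthermore,
\[
\int u=4\pi a\,,\qquad\int\frac u{|x|}=4\pi w(0)=0\,,\qquad\int uw=\int|\nabla w|^2\,.
\]
It follows that
\[
\int|\nabla w|^2+\int ju(1-w)^2=4\pi a+O(a^2)\,.
\]
The interaction and the kinetic energy (\ref{highm}) thus add up to at most $4\pi a\Phi(0)+CKa^2\rho^2$.

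We insert (\ref{mom}), drop the negative term containing $d^2$, and note that $16\pi a\rho_0d=m^2d$. Together with (\ref{t2}) and (\ref{lowm}), this gives
\[
\frac{\Tr\dH\Gamma-S(\Gamma)}{|\Lambda|}\le f_0+4\pi a(2\rho^2-\rho_0^2)+\half\int_{|p|\le K}h(m^2\gamma_2)\dq+C\ell a^2\rho^2\,.
\]
If $m>0$, then $\mu_0=0$ and $0\le p^{-2}-\gamma_2(p)\le1/2$. Hence $h(m^2\gamma_2)\le h(m^2/p^2)+m^4/p^2$. By (\ref{hint}), the term containing $h$ is at most $-m^3/(12\pi)+CKm^4$. The right side above is therefore at most $\fLY+C\ell a^2\rho^2$.

It remains to correct the density. By (\ref{t1}) and (\ref{dens}), along a subsequence of $L$ the density of $\Gamma$ converges to some $\rho'$ with $|\rho'-\rho|\le C_1a^2\rho^2$. By (\ref{ens}),
\[
f(1,\rho')\le\fLY(1,\rho)+C\ell a^2\rho^2\,.
\]
Now let $a\rho\le1$, and apply this result at the two densities $\rho\pm2C_1a^2\rho^2$. Since $a^2\rho$ is small, we obtain bounds on $f$ at one density below $\rho$ and at one above it. The function $f$ is convex in $\rho$, and $|\partial_\rho\fLY|\le C$. We conclude that $f(1,\rho)\le\fLY(1,\rho)+C\ell a^2\rho^2$. In general units, this reads
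\[
f\le\fLY+C\ell\,(a\rho)^2T^{1/2}\qquad\text{for }T\ge a\rho\,.
\]

\subsection{Uniformity in the Temperature}\label{s:unif}

We have proved (\ref{main}) for $T\ge T_*=a\rho\,\ell^{r_1}$. The remaining temperatures follow from general properties of the free energy. Note that $T_*\ll\rho^{2/3}$. For $T\le2T_*$,
\[
|\fLY-4\pi a\rho^2|\le C\big(T^{5/2}+a\rho T^{3/2}+T(a\rho)^{3/2}\big)\le CT_*^{5/2}\,.
\]
After increasing $r$, we therefore have
\begin{equation}\label{last}
|f-4\pi a\rho^2|\le C\ell^{\,r}(a\rho)^{5/2}
\end{equation}
at $T=T_*$ and at $T=2T_*$. As a function of $T$ at fixed $\rho$, the free energy is concave and non-increasing. For $T<T_*$ this implies
\[
f|_{T_*}\le f|_T\le2f|_{T_*}-f|_{2T_*}\,.
\]
Hence (\ref{last}) holds for all $T\le T_*$, and so does (\ref{main}). This completes the proof of Theorem~\ref{T1}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{BG} N. Barashkov and M. Gubinelli, {\it A variational method for $\Phi^4_3$}, Duke Math. J. {\bf 169}, 3339--3415 (2020).

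\bibitem{BBCD} G. Basti, C. Boccato, S. Cenatiempo, and A. Deuchert, {\it A new upper bound on the specific free energy of dilute Bose gases}, arXiv:2507.20877.

\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, and B. Schlein, {\it The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound}, arXiv:2603.13084; {\it Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general potentials}, arXiv:2609.25314.

\bibitem{BCGOPS} G. Basti, S. Cenatiempo, A. Giuliani, A. Olgiati, G. Pasqualetti, and B. Schlein, {\it Upper bound for the ground state energy of a dilute Bose gas of hard spheres}, arXiv:2212.04431.

\bibitem{ber} F.A. Berezin, {\it Covariant and contravariant symbols of operators}, Izv. Akad. Nauk, Ser. Mat. {\bf 36}, 1134--1167 (1972).

\bibitem{BDS} C. Boccato, A. Deuchert, and D. Stocker, {\it Upper bound for the grand canonical free energy of the Bose gas in the Gross-Pitaevskii limit}, arXiv:2305.19173.

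\bibitem{Brooks} M. Brooks, {\it Diagonalizing Bose gases in the Gross-Pitaevskii regime and beyond}, arXiv:2310.11347.

\bibitem{BOS} M. Brooks, J. Oldenburg, and D. Saint Aubin, {\it Upper bound for the free energy of the dilute Bose gas around the critical temperature}, arXiv:2612.40757.

\bibitem{DNN} A. Deuchert, P.T. Nam, and M. Napi\'orkowski, {\it The Gibbs state of the mean-field Bose gas}, arXiv:2501.19396.

\bibitem{dyson} F.J. Dyson, {\it Ground-state energy of a hard-sphere gas}, Phys. Rev. {\bf 106}, 20--26 (1957).

\bibitem{FGJMOT} S. Fournais, L. Junge, T. Girardot, L. Morin, M. Olivieri, and A. Triay, {\it The free energy of dilute Bose gases at low temperatures interacting via strong potentials}, arXiv:2408.14222.

\bibitem{FS} S. Fournais and J.P. Solovej, {\it The energy of dilute Bose gases}, Ann. of Math. {\bf 192}, 893--976 (2020); {\it II: The general case}, Invent. Math. {\bf 232}, 863--994 (2023).

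\bibitem{FSS} J. Fr\"ohlich, B. Simon, and T. Spencer, {\it Infrared bounds, phase transitions and continuous symmetry breaking}, Commun. Math. Phys. {\bf 50}, 79--95 (1976).

\bibitem{HHNST} F. Haberberger, C. Hainzl, P.T. Nam, R. Seiringer, and A. Triay, {\it The free energy of dilute Bose gases at low temperatures}, arXiv:2304.02405.

\bibitem{HHST} F. Haberberger, C. Hainzl, B. Schlein, and A. Triay, {\it Upper bound for the free energy of dilute Bose gases at low temperature}, arXiv:2405.03378.

\bibitem{janson} S. Janson, {\it Gaussian Hilbert Spaces}, Cambridge University Press (1997).

\bibitem{LY58} T.D. Lee and C.N. Yang, {\it Low-temperature behavior of a dilute Bose system of hard spheres. I. Equilibrium properties}, Phys. Rev. {\bf 112}, 1419--1429 (1958).

\bibitem{LNR} M. Lewin, P.T. Nam, and N. Rougerie, {\it Derivation of nonlinear Gibbs measures from many-body quantum mechanics}, J. \'Ec. polytech. Math. {\bf 2}, 65--115 (2015).

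\bibitem{Liang} H. Liang, {\it An upper-symbol approach to $\Phi^4_d$ limits of Bose gases}, arXiv:2609.26518.

\bibitem{lie} E.H. Lieb, {\it The classical limit of quantum spin systems}, Commun. Math. Phys. {\bf 31}, 327--340 (1973).

\bibitem{LSS} E.H. Lieb, R. Seiringer, and J.P. Solovej, {\it Ground state energy of the low density Fermi gas}, Phys. Rev. A {\bf 71}, 053605 (2005).

\bibitem{oberw} E.H. Lieb, R. Seiringer, J.P. Solovej, and J. Yngvason, {\it The Mathematics of the Bose Gas and its Condensation}, Birkh\"auser (2005).

\bibitem{LY98} E.H. Lieb and J. Yngvason, {\it Ground state energy of the low density Bose gas}, Phys. Rev. Lett. {\bf 80}, 2504--2507 (1998).

\bibitem{Mat} B. Mat\'ern, {\it Spatial Variation}, 2nd ed., Lecture Notes in Statistics, Vol. 36, Springer (1986).

\bibitem{meyer} Y. Meyer, {\it Wavelets and Operators}, Cambridge University Press (1992).

\bibitem{NRS} M. Napi\'orkowski, R. Reuvers, and J.P. Solovej, {\it The Bogoliubov free energy functional II. The dilute limit}, Commun. Math. Phys. {\bf 360}, 347--403 (2018).

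\bibitem{ohya} M. Ohya and D. Petz, {\it Quantum Entropy and Its Use}, Springer (2004).

\bibitem{rob} D.W. Robinson, {\it The Thermodynamic Pressure in Quantum Statistical Mechanics}, Lecture Notes in Physics, Vol. 9, Springer (1971).

\bibitem{rue} D. Ruelle, {\it Statistical Mechanics. Rigorous Results}, World Scientific (1999).

\bibitem{Sei} R. Seiringer, {\it Free energy of a dilute Bose gas: lower bound}, Commun. Math. Phys. {\bf 279}, 595--636 (2008).

\bibitem{Tal} M. Talagrand, {\it Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. {\bf 6}, 587--600 (1996).

\bibitem{YY} H.-T. Yau and J. Yin, {\it The second order upper bound for the ground energy of a Bose gas}, J. Stat. Phys. {\bf 136}, 453--503 (2009).

\bibitem{Yin} J. Yin, {\it Free energies of dilute Bose gases: upper bound}, J. Stat. Phys. {\bf 141}, 683--726 (2010).

\end{thebibliography}
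\end{document}
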